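\documentclass[a4paper]{amsart}
\usepackage[a4paper,width={16cm},left=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Singular solutions of critical fractional equations]
{On the singular solutions of the critical equation for the fractional powers of a Hardy operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
The positive solutions in the punctured space of the Sobolev-critical equation for the fractional powers of a Schr\"odinger operator with a Hardy potential are classified. Up to dilations, those of infinite energy form a one-parameter family of Fowler solutions. For the fractional Yamabe equation, every solution with a non-removable isolated singularity is shown to be asymptotic to a Fowler solution, with the optimal rate. The proofs combine a weighted inequality for the linearized equations with a Pohozaev-type invariant.
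\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The subject of this paper is the critical equation
\begin{equation}\label{eq_main}
L_\alpha^s u=u^{\frac{N+2s}{N-2s}},\quad u>0,\qquad\text{where}\quad L_\alpha:=-\Delta-\frac{\alpha}{|x|^2},
\end{equation}
with a possible singularity at $0\in\R^N$. Here $s\in(0,1)$ and
\begin{equation}\label{hp_alpha}
N\ge2,\ \alpha=0\qquad\text{or}\qquad N\ge3,\ 0<\alpha<\Big(\frac{N-2}{2}\Big)^2 .
\end{equation}
For $\alpha=0$ this is the fractional Yamabe equation. Its solutions in $\R^N\setminus\{0\}$ describe the conformal metrics of constant positive fractional curvature on the twice punctured sphere.

The behaviour at $0$ of finite energy solutions of $L_\alpha^su=gu$ was determined by Siclari \cite{Si}, in bounded domains and also for cylindrical potentials, under the assumption $|g|+|x\cdot\nabla g|\le C|x|^{-2s+\e}$ with $\e>0$. In that case an Almgren monotonicity formula shows that the asymptotic profiles are homogeneous. See \cite{FF} for the fractional Laplacian with a Hardy potential. A singular solution of \eqref{eq_main} has infinite energy, and $g=u^{4s/(N-2s)}$ has exactly the size $|x|^{-2s}$. In this borderline case $\e=0$ the potential survives the blow-up, and the profiles are themselves solutions of \eqref{eq_main} in $\R^N\setminus\{0\}$. The main problem is to classify them.

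For $s=1$ and $\alpha=0$ the answer is the theorem of Caffarelli, Gidas and Spruck \cite{CGS}. The singular solutions in $\R^N\setminus\{0\}$ are the Fowler, or Delaunay, solutions $|x|^{-(N-2)/2}\Psi(\log|x|)$, where $\Psi$ runs through the positive periodic orbits of a planar Hamiltonian system. Every solution with a non-removable isolated singularity is asymptotic to one of them. We refer to \cite{KMPS} for refined asymptotics, to \cite{Te} for the Hardy potential, and to \cite{FK} for the classification when $s=2$.

For $s\in(0,1)$ and $\alpha=0$, Caffarelli, Jin, Sire and Xiong \cite{CJSX} proved the sharp blow-up rate, asymptotic radial symmetry, and the radial symmetry of singular solutions in $\R^N\setminus\{0\}$. However, the radial equation is still nonlocal, so there is no phase plane at hand. A conserved Hamiltonian was found in \cite{DG}, periodic solutions were constructed in \cite{DDGW,JX}, and linear equations with asymptotically constant coefficients were analysed in \cite{ACDFGW}. A classification for $s$ close to $1$ was obtained in \cite{ADDRW}. The uniqueness theorems for related nonlocal equations in \cite{FLS,FW,JZZ,GWZ} concern decaying solutions. To the best of our knowledge, three questions have remained open for general $s$, even when $\alpha=0$. Is every singular solution in $\R^N\setminus\{0\}$ periodic in the above sense? Do the periodic solutions form a single family? Does a solution with an isolated singularity converge to one of them?

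We answer all three in the affirmative. Theorem \ref{theorem_classification} classifies all solutions in $\R^N\setminus\{0\}$, for every $s\in(0,1)$ and every $\alpha$ as in \eqref{hp_alpha}. Theorem \ref{theorem_asymptotics} gives the asymptotics at an isolated singularity for $\alpha=0$, and so completes the fractional version of the theorem of Caffarelli, Gidas and Spruck. For $\alpha=0$ the classification also holds when $1<s<2$, see Theorem \ref{theorem_higher}.

Our approach recovers the missing phase plane. In the variable $t=\log|x|$, the difference of two radial solutions solves a linear equation $P\phi=q\phi$, and the method of moving spheres gives $|q'|\le2sq$. For every such potential we prove a coercive inequality with one specific exponential weight. It implies that the solutions of $P\phi=q\phi$ of moderate growth form a space of dimension exactly two, with a nondegenerate Wronskian. Consequently every orbit of positive solutions is isolated in its level set of a Pohozaev-type invariant, and the classification follows by compactness and continuation.

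The multiplier in the weighted inequality is the one behind the monotonicity formula of Cabr\'e and Sire \cite{CSi} and of Frank, Lenzmann and Silvestre \cite{FLS}, which we use on the Fourier side. The idea that an inequality for a symbol on a vertical line can force planar dynamics goes back to R.~A.~Smith, see \cite{Sm}. Symplectic spaces of tempered Jacobi fields appear in \cite{MPU} for $s=1$, and Hamiltonian structures for convolution equations are studied in \cite{BS}.

Here is the plan of the paper. Section \ref{sec_setting} contains the definitions and the main statements. In Section \ref{sec_prelim} we prove radial symmetry and introduce weighted Sobolev spaces. Section \ref{sec_linear} is devoted to the linear problem and Section \ref{sec_pohozaev} to the Pohozaev-type invariant. The classification is proved in Section \ref{sec_classification} and the asymptotics in Section \ref{sec_blowup}. Section \ref{sec_higher} treats $1<s<2$, and Appendix \ref{sec_appendix} contains the proof of a reflection inequality for $L_\alpha^{-s}$.

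\section{Functional Setting and Main Results}\label{sec_setting}

Throughout the paper
\[
p:=\frac{N+2s}{N-2s},\qquad \mu:=\frac{N-2s}{2},\qquad
\sigma:=1+\sqrt{\Big(\frac{N-2}{2}\Big)^2-\alpha},\qquad m:=\sigma-s .
\]
Note that $(p-1)\mu=2s$, $\sigma\ge1$ and $m>0$. By the Hardy inequality, $L_\alpha$ is a nonnegative self-adjoint operator with form domain $H^1(\R^N)$. The operator
\[
G_\alpha:=L_\alpha^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-tL_\alpha}\,dt
\]
has a positive kernel, so it acts on all nonnegative measurable functions. In particular $G_0$ is the Riesz potential, with kernel $C|x-x'|^{-2\mu}$. By a \emph{solution of \eqref{eq_main} in $\R^N\setminus\{0\}$} we mean a positive function $u\in C(\R^N\setminus\{0\})$ such that
\begin{equation}\label{eq_integral}
u=G_\alpha(u^p)\quad\text{a.e. in }\R^N .
\end{equation}
No symmetry, growth or energy condition is imposed.

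\begin{remark}
Let $\mc L_s:=L^1(\R^N,(1+|x|)^{-N-2s}dx)$. A positive $u\in C^2(\R^N\setminus\{0\})\cap\mc L_s$ which solves $(-\Delta)^su=u^p$ pointwise in $\R^N\setminus\{0\}$ satisfies \eqref{eq_integral} with $\alpha=0$. Indeed points are polar, so the Riesz decomposition \cite{La} gives $u=G_0(u^p)+a|x|^{2s-N}+b$ with $a,b\ge0$. If $a$ or $b$ were positive, $G_0(u^p)$ would be infinite.
\end{remark}

The action of $L^s_\alpha$ on radial functions is described by the symbol
\begin{equation}\label{def_Theta}
\Theta(\la):=4^s\,\frac{\Gamma\big(\frac{\sigma+s+\la}2\big)\Gamma\big(\frac{\sigma+s-\la}2\big)}
{\Gamma\big(\frac{\sigma-s+\la}2\big)\Gamma\big(\frac{\sigma-s-\la}2\big)} .
\end{equation}
For $\alpha=0$ the next result is well known, see \cite{DG,ACDFGW}.

\begin{proposition}\label{prop_kernel}
There is a positive even function $k$ such that, for every nonnegative or bounded $f$,
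\[
G_\alpha\big(|x|^{-\mu-2s}f(\log|x|)\big)=|x|^{-\mu}(k*f)(\log|x|).
\]
It satisfies $\int_\R k(t)e^{-\la t}dt=1/\Theta(\la)$ for $|\Re\la|<m$, and
\begin{equation}\label{eq_series}
k(t)=\sum_{j=0}^\infty c_je^{-m_j|t|},\qquad m_j:=m+2j,\quad c_j>0 .
\end{equation}
\end{proposition}

\begin{proof}
On radial functions $e^{-tL_\alpha}$ has the kernel
$(rr')^{1-N/2}(2t)^{-1}e^{-(r^2+r'^2)/4t}I_{\sigma-1}(rr'/2t)$
with respect to $r'^{N-1}dr'$, where $I_\nu$ and, below, $K_\nu$ are the modified Bessel functions. The substitution $\tau=rr'/2t$ gives the first claim with
\[
k(t)=\frac{2^{-s}}{\Gamma(s)}\int_0^\infty\tau^{-s}e^{-\tau\cosh t}I_{\sigma-1}(\tau)\,d\tau .
\]
The Laplace transform of $k$ is $2^{1-s}\Gamma(s)^{-1}\int_0^\infty\tau^{-s}K_\la(\tau)I_{\sigma-1}(\tau)\,d\tau$. This equals $1/\Theta(\la)$ by \cite[6.576.5]{GR} and the Gauss summation formula.

Let $b(t):=2\Gamma(s)^{-1}e^{-mt}(1-e^{-2t})^{s-1}$ for $t>0$. By the Beta integral its Laplace transform is $\Gamma(\frac{m+\la}2)/\Gamma(\frac{m+\la}2+s)$. Hence $k(t)=4^{-s}\int_0^\infty b(|t|+\tau)b(\tau)\,d\tau$. Expanding $b(|t|+\tau)$ by the binomial series, whose coefficients are positive, we obtain \eqref{eq_series}.
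\end{proof}

Thus $u=|x|^{-\mu}w(\log|x|)$ solves \eqref{eq_integral} if and only if
\begin{equation}\label{eq_line}
w=k*w^p\quad\text{in }\R .
\end{equation}
The only positive constant solution is $c_*:=\Theta(0)^{1/(p-1)}$. By \eqref{eq_series}, $1/\Theta(i\xi)=\sum_j2c_jm_j/(m_j^2+\xi^2)$. Therefore $\xi\mapsto\Theta(i\xi)$ has a positive derivative on $(0,\infty)$ and tends to infinity. We define $\xi_*>0$ and $h_*<0$ by
\[
\Theta(i\xi_*)=p\,\Theta(0),\qquad h_*:=-\frac sN\,c_*^{p+1}.
\]

\begin{theorem}\label{theorem_classification}
Let $s\in(0,1)$ and assume \eqref{hp_alpha}. There is a family $\{\Psi_h\}_{h\in[h_*,0]}$ of positive even solutions of \eqref{eq_line} with the following properties.
\begin{itemize}
\item[(i)] $\Psi_{h_*}\equiv c_*$.
\item[(ii)] If $h\in(h_*,0)$, then $\Psi_h$ is smooth and periodic with minimal period $T(h)$, and $\Psi_h'<0$ in $(0,T(h)/2)$. The function $T$ is of class $C^1$, with $T(h)\to2\pi/\xi_*$ as $h\to h_*$ and $T(h)\to\infty$ as $h\to0$.
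\item[(iii)] $e^{m|t|}\Psi_0(t)$ has a finite positive limit as $|t|\to\infty$.
\item[(iv)] Every solution of \eqref{eq_main} in $\R^N\setminus\{0\}$ has the form
\[
u(x)=|x|^{-\mu}\,\Psi_h(\log|x|+\tau)
\]
for exactly one $h\in[h_*,0]$ and some $\tau\in\R$. The only exceptions occur for $\alpha=0$, and they are the translates in $x$ of the solutions with $h=0$, that is, of the standard bubbles.
\end{itemize}
\end{theorem}

The parameter $h$ is the value of the Pohozaev-type invariant \eqref{def_H}. We call the solutions with $h<0$ \emph{Fowler solutions}.

\begin{theorem}\label{theorem_asymptotics}
Let $N\ge2$, $s\in(0,1)$ and $\alpha=0$. Let $u\in C^2(B_1\setminus\{0\})\cap\mc L_s$ be nonnegative in $\R^N$ and solve $(-\Delta)^su=u^p$ in $B_1\setminus\{0\}$. Then either $u$ extends continuously to $0$, or there exist $h\in[h_*,0)$ and $\tau\in\R$ such that
\[
u(x)=|x|^{-\mu}\,\Psi_h(\log|x|+\tau)\,\big(1+O(|x|)\big)\quad\text{as }x\to0 .
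\]
\end{theorem}

\begin{theorem}\label{theorem_higher}
If $\alpha=0$, Theorem \ref{theorem_classification} also holds for the solutions of \eqref{eq_integral} when $1<s<\min\{2,N/2\}$.
\end{theorem}

\begin{remark}
The error $O(|x|)$ is optimal. Indeed, two Kelvin transforms and a translation by $a\in\R^N$ turn $c_*|x|^{-\mu}$ into the solution
\[
c_*|x|^{-2\mu}\big|x/|x|^2-a\big|^{-\mu}=c_*|x|^{-\mu}\big(1+\mu\,a\cdot x+O(|x|^2)\big).
\]
Theorem \ref{theorem_asymptotics} is restricted to $\alpha=0$ because it uses the a priori estimates of \cite{CJSX}. We make no claim about the monotonicity of $T$.
\end{remark}

\section{Preliminaries}\label{sec_prelim}

\subsection{Radial symmetry}
Let $B=B_\rho(x_0)$ be a ball with $0\notin\overline B$. We set $J(x):=\rho/|x-x_0|$ and
\[
x^*:=x_0+J(x)^2(x-x_0),\qquad u^*(x):=J(x)^{N-2s}u(x^*),\qquad f^\sharp(x):=J(x)^{N+2s}f(x^*),
\]
so that $(u^p)^\sharp=(u^*)^p$. The operator $L_\alpha^s$ is not conformally covariant if $\alpha>0$, but the following inequality, proved in Appendix \ref{sec_appendix}, is an adequate substitute.

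\begin{proposition}\label{prop_reflection}
Let $f\ge0$ satisfy $f\le f^\sharp$ in $B$ and $G_\alpha f<\infty$ a.e. Then $G_\alpha f\le(G_\alpha f)^*$ a.e. in $B$. If $f\not\equiv0$, the inequality is strict a.e. in $B$, unless $\alpha=0$ and $f=f^\sharp$ a.e.
\end{proposition}

It allows us to use the method of moving spheres in integral form, see \cite{CLO,Li}.

\begin{proposition}\label{prop_radial}
A solution $u$ of \eqref{eq_integral} is radial and nonincreasing, unless $\alpha=0$ and $u$ is a bubble $C(\la/(\la^2+|x-x_1|^2))^\mu$.
\end{proposition}

\begin{proof}
By the Hardy inequality $L_\alpha\ge\e(-\Delta)$ for some $\e>0$, so $G_\alpha\le\e^{-s}G_0$ as quadratic forms. By the Hardy--Littlewood--Sobolev inequality, $G_\alpha$ is bounded from $L^{(p+1)/p}$ to $L^{p+1}$.

Fix $x_0\neq0$. For $\rho\in(0,|x_0|)$ let $A_\rho:=\{x\in B:u>u^*\}$, $f_1:=(u^p-(u^*)^p)1_{A_\rho}$ and $f_0:=u^p-f_1$. Then $0\le f_0\le f_0^\sharp$ in $B$, and Proposition \ref{prop_reflection} gives
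\[
u\le(G_\alpha f_0)^*+G_\alpha f_1\le u^*+G_\alpha f_1\quad\text{a.e. in }B .
\]
Since $f_1\le pu^{p-1}(u-u^*)$ in $A_\rho$, the H\"older inequality yields
\[
\norm{u-u^*}_{L^{p+1}(A_\rho)}\le C\norm{u}_{L^{p+1}(A_\rho)}^{p-1}\norm{u-u^*}_{L^{p+1}(A_\rho)} .
\]
These norms are finite because $u$ is bounded in $B$. Hence $A_\rho$ is empty as soon as $\int_{A_\rho}u^{p+1}$ is smaller than a fixed constant.

The set of $\rho\in(0,|x_0|)$ with $A_\rho=\emptyset$ therefore contains all small $\rho$, and it is relatively closed. Let $\rho_0$ belong to it. If $\alpha=0$ and $u=u^*$ for this radius, then $u\in L^{p+1}(\R^N)$, and such solutions are bubbles by \cite{CLO,Li}. Otherwise $u<u^*$ a.e. in $B_{\rho_0}(x_0)$ by Proposition \ref{prop_reflection}. Then $1_{A_\rho}\to0$ a.e. as $\rho\to\rho_0$, so $A_\rho=\emptyset$ for $\rho$ near $\rho_0$.

Thus, apart from the bubbles, $u\le u^*$ in every ball $B$ with $0\notin\overline B$. Let $|x|>|x'|>0$. The closed half-space of points at least as close to $x$ as to $x'$ does not contain $0$. Exhausting its interior by balls tangent to its boundary at $(x+x')/2$, we get $u(x)\le u(x')$. The claim follows by continuity.
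\end{proof}

Let $\mc S$ be the set of continuous nonnegative solutions of \eqref{eq_line}, with the topology of locally uniform convergence. It is invariant under translations and under $t\mapsto-t$. The \emph{orbit} of $w\in\mc S$ is the set of its translates.

\begin{corollary}\label{cor_S}
The elements of $\mc S$ are uniformly bounded and satisfy $|w'|\le\mu w$. In particular $\mc S$ is compact. If $w\in\mc S\setminus\{0\}$, then $w>0$ and $\sup w\ge c_*$.
\end{corollary}

\begin{proof}
If $w\ne0$, then $w>0$ because $k>0$. By Proposition \ref{prop_radial}, both $e^{-\mu t}w(t)$ and $e^{-\mu t}w(-t)$ are nonincreasing, that is $|w'|\le\mu w$. Hence $w(t)\ge w(t)^p\int_\R k(\tau)e^{-p\mu|\tau|}d\tau$, which bounds $w$. Compactness follows from the Arzel\`a--Ascoli and dominated convergence theorems. Finally $\sup w\le(\sup w)^p/\Theta(0)$.
\end{proof}

\subsection{Weighted Sobolev spaces}
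For $a,r\in\R$ let $H^r_a:=\{\phi:e^{-at}\phi\in H^r(\R)\}$, and let
\[
Y^r:=H^r_\sigma\cap H^r_{-\sigma},\qquad X^r:=H^r_\sigma+H^r_{-\sigma},\qquad X:=X^{1+2s}.
\]
The norms of $Y^r$ and $X^r$ are $\norm{\phi\cosh(\sigma t)}_{H^r}$ and $\norm{\phi/\cosh(\sigma t)}_{H^r}$. The space $C_c^\infty(\R)$ is dense in both, and $X^{-r}$ is the dual of $Y^r$ for the pairing $\langle\cdot,\cdot\rangle$ of $L^2(\R)$. Bounded Lipschitz functions belong to $X^1$ and are multipliers of all these spaces when $|r|\le1$. Weak convergence in $X$ implies locally uniform convergence.

Let $P$ be the Fourier multiplier with symbol $\Theta(i\xi)$. The function $\Theta$ is even and holomorphic for $|\Re\la|<\sigma+s$. Its only zeros with $|\Re\la|\le\sigma$ are $\pm m$, and they are simple. Let $|a|<\sigma+s$. By Stirling's formula $\Theta(a+i\xi)$ is an elliptic symbol of order $2s$, and by a shift of contour it is the symbol of $e^{-at}Pe^{at}$. Hence $P$ is bounded from $H^{r+2s}_a$ to $H^r_a$, from $Y^{r+2s}$ to $Y^r$ and, being symmetric, from $X^{r+2s}$ to $X^r$.

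We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(t)+\chi(-t)=1$. Multiplication by $\chi$ maps $X^r$ into $H^r_\sigma$, and multiplication by $1-\chi$ maps it into $H^r_{-\sigma}$.

\begin{proposition}\label{prop_P}
Let $r\in\R$.
\begin{itemize}
\item[(i)] $P:H^{r+2s}_{\pm\sigma}\to H^r_{\pm\sigma}$ is an isomorphism.
\item[(ii)] $P(Y^{r+2s})=\{f\in Y^r:\langle f,e^{mt}\rangle=\langle f,e^{-mt}\rangle=0\}$, and the kernel of $P$ in $X^r$ is spanned by $e^{\pm mt}$.
\item[(iii)] If $\phi\in X^{r'}$ for some $r'$ and $P\phi\in X^r$, then $\phi\in X^{r+2s}$.
\item[(iv)] If $v,f\in L^\infty(\R)$, then $Pv=f$ if and only if $v=k*f$.
\item[(v)] The commutator $[P,\chi]$ is compact from $X$ to $Y^1$.
\end{itemize}
\end{proposition}

\begin{proof}
Claim (i) holds because $\Theta$ does not vanish on $\Re\la=\pm\sigma$. Let $R_\pm$ be the two inverses. For $f\in C_c^\infty(\R)$, and then for $f\in Y^r$ by density, the residue theorem gives
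\[
R_+f-R_-f=\sum_{\la=\pm m}\frac{\langle f,e^{-\la\,\cdot}\rangle}{\Theta'(\la)}\,e^{\la t}.
\]
This proves the first part of (ii), and the second follows by duality. In (iii), the difference $\phi-R_+(\chi P\phi)-R_-((1-\chi)P\phi)$ lies in the kernel of $P$, which is contained in $X^{r+2s}$. For (iv), we have $k*P\zeta=\zeta$ for test functions $\zeta$, hence $P(k*f)=f$. Moreover the kernel of $P$ contains no nonzero bounded function.

To prove (v), write $[P,\chi]=(1-\chi)P\chi-\chi P(1-\chi)$ and fix $a\in(\sigma,\sigma+s)$. If $\phi$ ranges in a bounded subset of $X$, then $\chi\phi$ is bounded in $H_a^{1+2s}$ and $(1-\chi)\phi$ in $H_{-a}^{1+2s}$. So $\cosh(at)[P,\chi]\phi$ is bounded in $H^1$. Furthermore $e^{\mp\sigma t}[P,\chi]e^{\pm\sigma t}$ are pseudodifferential operators of order $2s-1$, so $[P,\chi]\phi$ is bounded in $H^2_{loc}$. We conclude by the Rellich theorem.
\end{proof}

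In particular, every $w\in\mc S$ belongs to $X$ and solves $Pw=w^p$. Conversely, every bounded continuous nonnegative solution of this equation belongs to $\mc S$.

\section{A Weighted Inequality and the Linear Problem}\label{sec_linear}

The choice of the weights $e^{\pm\sigma t}$ is explained by the following property of the symbol.

\begin{lemma}\label{lemma_symbol}
There exists $\theta>0$ such that $-\Re\big[(s-i\xi)\Theta(\sigma+i\xi)\big]\ge\theta$ for every $\xi\in\R$.
\end{lemma}

\begin{proof}
By symmetry and continuity we may assume $\xi=2y>0$. From \eqref{def_Theta} and $\Gamma(z+1)=z\Gamma(z)$,
\[
-(s-i\xi)\Theta(\sigma+i\xi)=2^{2s-1}(s^2+\xi^2)\,
\frac{\Gamma(\frac s2-iy)}{\Gamma(1-\frac s2-iy)}\,
\frac{\Gamma(\sigma+\frac s2+iy)}{\Gamma(\sigma-\frac s2+iy)} .
\]
The function
\[
\gamma(x):=\frac{\partial}{\partial x}\arg\Gamma(x+iy)=\sum_{j=0}^\infty\frac{y}{(x+j)^2+y^2}
\]
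is positive and decreasing for $x>0$. The argument of the product above is
\begin{equation}\label{eq_argument}
\vartheta=\int_{s/2}^{1-s/2}\gamma\,dx+\int_{\sigma-s/2}^{\sigma+s/2}\gamma\,dx .
\end{equation}
Since $\sigma\ge1$, we get
\begin{equation}\label{ineq_argument}
\vartheta\le\int_{s/2}^{1+s/2}\gamma\,dx=\int_{s/2}^\infty\frac{y}{x^2+y^2}\,dx=\arctan\frac\xi s .
\end{equation}
As $\vartheta>0$, it follows that $\cos\vartheta\ge s/|s-i\xi|$, that is
\begin{equation}\label{ineq_symbol}
-\Re\big[(s-i\xi)\Theta(\sigma+i\xi)\big]\ge s\,|\Theta(\sigma+i\xi)| .
\end{equation}
The right-hand side is continuous and positive on $\R$, and it diverges as $|\xi|\to\infty$.
\end{proof}

We say that a potential $q$ is \emph{admissible} if it is nonnegative, bounded, Lipschitz, and
\begin{equation}\label{hp_q}
|q'|\le2sq+\theta\quad\text{a.e. in }\R .
\end{equation}

\begin{proposition}\label{prop_weighted}
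If $q$ is admissible, then
\begin{equation}\label{ineq_weighted}
\norm{\phi}_{H^{1+2s}_{\pm\sigma}}\le C\norm{(P-q)\phi}_{H^1_{\pm\sigma}}\quad\text{for every }\phi\in H^{1+2s}_{\pm\sigma},
\end{equation}
where $C$ depends on $q$ only through an upper bound for $\norm{q}_{L^\infty}$.
\end{proposition}

\begin{proof}
By reflection and density it is enough to consider the sign $+$ and real $\phi\in C_c^\infty(\R)$. Let $\varphi:=e^{-\sigma t}\phi$ and $f:=e^{-\sigma t}(P-q)\phi$. By the Plancherel theorem, Lemma \ref{lemma_symbol} and \eqref{hp_q},
\[
-\int_\R f(\varphi'+s\varphi)\,dt
=-\int_\R\Re\big[(s-i\xi)\Theta(\sigma+i\xi)\big]|\hat\varphi|^2d\xi+\int_\R\Big(sq-\frac{q'}2\Big)\varphi^2dt
\ge\frac\theta2\norm{\varphi}_{L^2}^2 .
\]
The left-hand side equals $\int_\R(f'-sf)\varphi\,dt$, hence $\norm{\varphi}_{L^2}\le C\norm{f}_{H^1}$. By Proposition \ref{prop_P}(i) we also have $\norm{\varphi}_{H^{1+2s}}\le C(\norm{f}_{H^1}+\norm{\varphi}_{H^1})$. Interpolating the last norm between $L^2$ and $H^{1+2s}$ we obtain \eqref{ineq_weighted}.
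\end{proof}

For an admissible $q$ let
\[
E_q:=\{\phi\in X^{-1}:P\phi=q\phi\}.
\]
Repeated use of Proposition \ref{prop_P}(iii) shows that $E_q\subset X$. We define
\[
\omega(\phi,\psi):=\langle[P,\chi]\phi,\psi\rangle\qquad\text{for }\phi\in X,\ \psi\in X^{-1}.
\]
For test functions $\omega(\phi,\psi)=\int_\R\chi(\phi P\psi-\psi P\phi)\,dt$, so $\omega$ is antisymmetric on $X\times X$. When $s=1$ it is an average of the Wronskian $\phi\psi'-\phi'\psi$. By Proposition \ref{prop_P}(v),
\begin{equation}\label{eq_weak_continuity}
\omega(\phi_n,\psi_n)\to\omega(\phi,\psi)\quad\text{if }\phi_n\rightharpoonup\phi\text{ in }X\text{ and }\psi_n\rightharpoonup\psi\text{ in }X^{-1}.
\end{equation}

\begin{theorem}\label{theorem_two}
If $q$ is admissible, then $\dim E_q=2$. Two functions $\phi,\psi\in E_q$ are linearly dependent if and only if $\omega(\phi,\psi)=0$.
\end{theorem}

\begin{proof}
For $\tau\in[0,1]$ the potential $\tau q$ is admissible. Adding the two inequalities \eqref{ineq_weighted}, we see that $P-\tau q:Y^{1+2s}\to Y^1$ is injective with closed range. The index is constant along a norm-continuous path of semi-Fredholm operators \cite[Chapter IV, \S5]{Ka}, and for $\tau=0$ it is $-2$ by Proposition \ref{prop_P}(ii). So the range of $P-q$ has codimension two. Its annihilator is $E_q$, hence $\dim E_q=2$.

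It remains to show that the antisymmetric form $\omega$ is nondegenerate on $E_q$. Let $\phi\in E_q$ satisfy $\omega(\phi,\psi)=0$ for all $\psi\in E_q$. Then $(P-q)(\chi\phi)=[P,\chi]\phi$ lies in the range above, say it equals $(P-q)\zeta$ with $\zeta\in Y^{1+2s}$. The functions $\chi\phi-\zeta\in H_\sigma^{1+2s}$ and $(1-\chi)\phi+\zeta\in H_{-\sigma}^{1+2s}$ are annihilated by $P-q$. By \eqref{ineq_weighted} both vanish, and so does their sum $\phi$.
\end{proof}

\begin{proposition}\label{prop_limits}
Let $q_n$ be admissible and uniformly bounded, with $q_n\to q$ locally uniformly. If $\norm{\phi_n}_X=1$ and $\norm{(P-q_n)\phi_n}_{X^1}\to0$, then a subsequence of $\phi_n$ converges weakly in $X$ to some $\phi\in E_q\setminus\{0\}$.
\end{proposition}

\begin{proof}
Any weak limit $\phi$ belongs to $E_q$. Applying \eqref{ineq_weighted} to $\chi\phi_n$ and $(1-\chi)\phi_n$ we get
\[
1=\norm{\phi_n}_X\le C\big(\norm{(P-q_n)\phi_n}_{X^1}+\norm{[P,\chi]\phi_n}_{Y^1}\big).
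\]
By Proposition \ref{prop_P}(v) it follows that $[P,\chi]\phi\neq0$.
\end{proof}

\section{A Pohozaev-type Invariant}\label{sec_pohozaev}

For the blow-up analysis we also need to handle approximate solutions. Fix any $R$ larger than the bound in Corollary \ref{cor_S}, define $\delta>0$ by $p(p-1)R^{p-1}\delta=\theta$, and let
\[
\mc A:=\{v\in X:\ 0\le v\le R,\ |v'|\le(\mu+\delta)v\},\qquad \mc E(v):=Pv-v^p\in X^1 .
\]
The set $\mc A$ is convex and contains $\mc S$. For $v\in\mc A$ and $w\in\mc S$ we have
\begin{equation}\label{eq_difference}
(P-q)(v-w)=\mc E(v),\qquad q:=p\int_0^1\big(w+\tau(v-w)\big)^{p-1}d\tau .
\end{equation}
This potential is admissible, because $q\le pR^{p-1}$ and, since $(p-1)\mu=2s$,
\[
|q'|\le(p-1)(\mu+\delta)q\le2sq+\theta .
\]
Differentiating $Pw=w^p$, we also see that $w'\in E_{pw^{p-1}}$. In particular $w\in C^1(\R)$.

\begin{lemma}\label{lemma_strong}
If $v_n\in\mc A$ converge locally uniformly to $w\in\mc S$ and $\norm{\mc E(v_n)}_{X^1}\to0$, then $v_n\to w$ in $X$.
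\end{lemma}

\begin{proof}
Otherwise $\norm{v_n-w}_X\ge c>0$ along a subsequence. By \eqref{eq_difference} and Proposition \ref{prop_limits}, the functions $(v_n-w)/\norm{v_n-w}_X$ would have a nonzero weak limit point, although they tend to $0$ locally uniformly.
\end{proof}

For $v\in X$ nonnegative on $[-1,1]$ we define
\begin{equation}\label{def_H}
\mc H(v):=-\frac12\,\omega(v,v')+\int_\R\chi'\Big(\frac{v^{p+1}}{p+1}-\frac12\,vPv\Big)dt .
\end{equation}
This functional plays the role of the Pohozaev integral of \cite{CJSX} and of the Hamiltonian of \cite{DG}. When $s=1$ it is an average of $\frac12(v')^2-\frac{m^2}2v^2+\frac1{p+1}v^{p+1}$. It is continuous in the norm of $X$, smooth near positive functions, and invariant under $t\mapsto-t$. Moreover $\mc H(0)=0$ and $\mc H(c_*)=h_*$.

\begin{proposition}\label{prop_pohozaev}
For every $v\in\mc A$ and $\tau\in\R$,
\begin{equation}\label{eq_pohozaev}
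\frac{d}{d\tau}\mc H(v(\cdot+\tau))=-\int_\R\chi'(t-\tau)\,v'(t)\,\mc E(v)(t)\,dt .
\end{equation}
If $w\in\mc S\setminus\{0\}$, then $d\mc H(w)\psi=-\omega(\psi,w')$ for $\psi\in X$. If also $v\in\mc A\setminus\{0\}$ and $\phi:=v-w$, then
\begin{equation}\label{ineq_expansion}
\Big|\mc H(v)-\mc H(w)+\omega\Big(\phi,\frac{v'+w'}2\Big)\Big|\le C\big(\norm{\phi}_X^3+\norm{\phi}_X\norm{\mc E(v)}_{X^1}\big),
\end{equation}
where $C$ depends on $v,w$ only through a positive lower bound for them on $[-1,1]$.
\end{proposition}

\begin{proof}
Let $Q(v):=-\frac12\omega(v,v')-\frac12\int_\R\chi'vPv\,dt$. For test functions, an integration by parts gives $Q(v)=\int_\R\chi v'Pv\,dt$. Hence, with $\phi=v-w$ and $z=(v+w)/2$,
\begin{align*}
Q(v(\cdot+\tau))-Q(v)&=\int_\R\big(\chi(t-\tau)-\chi(t)\big)v'Pv\,dt,\\
Q(v)-Q(w)&=-\omega(\phi,z')-\int_\R\chi'\phi\,Pz\,dt .
\end{align*}
Both identities extend to $v,w\in X$ by density. The first one implies \eqref{eq_pohozaev}, and the second one gives the formula for $d\mc H(w)$. It also gives \eqref{ineq_expansion}, since $2Pz=v^p+w^p+\mc E(v)$ and, by the trapezoidal rule,
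\[
\Big|\frac{v^{p+1}-w^{p+1}}{p+1}-\phi\,\frac{v^p+w^p}{2}\Big|\le C|\phi|^3\quad\text{on }[-1,1]. \qedhere
\]
\end{proof}

By \eqref{eq_pohozaev} and Lemma \ref{lemma_strong}, $\mc H$ is constant on each orbit and continuous on $\mc S$. So the level sets
\[
\mc S_h:=\{w\in\mc S:\mc H(w)=h\}
\]
are compact, and they are invariant under translations and reflection. We also note that, by Theorem \ref{theorem_two},
\begin{equation}\label{eq_E_constant}
E_{pc_*^{p-1}}=\operatorname{span}\{\cos\xi_*t,\ \sin\xi_*t\}.
\end{equation}

\begin{proposition}\label{prop_stability}
Let $v_n\in\mc A$ and $w_n\in\mc S$ converge locally uniformly to the same $w\in\mc S\setminus\{0\}$, and let $\norm{\mc E(v_n)}_{X^1}\to0$. Then there is $C>0$ such that the following holds for large $n$.
\begin{itemize}
\item[(i)] If $w$ is not constant, there are $\tau_n\to0$ with
\[
\norm{v_n-w_n(\cdot+\tau_n)}_X\le C\big(\norm{\mc E(v_n)}_{X^1}+|\mc H(v_n)-\mc H(w_n)|\big).
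\]
\item[(ii)] If $w=c_*$, then $\norm{v_n-c_*}_X^2\le C\big(\norm{\mc E(v_n)}_{X^1}^2+|\mc H(v_n)-h_*|\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Fix $t_0$ with $w'(t_0)\neq0$. By the intermediate value theorem there are $\tau_n\to0$ such that $\phi_n:=v_n-w_n(\cdot+\tau_n)$ vanishes at $t_0$. By Lemma \ref{lemma_strong}, $d_n:=\norm{\phi_n}_X\to0$. If the claim fails, then along a subsequence $d_n>0$ and
\[
\norm{\mc E(v_n)}_{X^1}+|\mc H(v_n)-\mc H(w_n)|=o(d_n).
\]
By \eqref{eq_difference} and Proposition \ref{prop_limits} we may assume $\phi_n/d_n\rightharpoonup\phi\in E_{pw^{p-1}}\setminus\{0\}$, and $\phi(t_0)=0$. Dividing \eqref{ineq_expansion} by $d_n$ and using \eqref{eq_weak_continuity}, we get $\omega(\phi,w')=0$. By Theorem \ref{theorem_two}, $\phi$ is a nonzero multiple of $w'$. This contradicts $w'(t_0)\neq0$.

(ii) Let $d_n:=\norm{v_n-c_*}_X\to0$. If the claim fails, we find in the same way a weak limit $\phi\ne0$ of $(v_n-c_*)/d_n$ in the space \eqref{eq_E_constant}. Dividing \eqref{ineq_expansion} by $d_n^2$ we get $\omega(\phi,\phi')=0$. But $\phi$ and $\phi'$ are linearly independent elements of that space, which contradicts Theorem \ref{theorem_two}.
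\end{proof}

\section{The Classification}\label{sec_classification}

\begin{proposition}\label{prop_periodic}
Every $w\in\mc S$ is either periodic, possibly constant, or tends to $0$ as $|t|\to\infty$. In the second case $\mc H(w)=0$.
\end{proposition}

\begin{proof}
If $w$ does not tend to $0$, there are $|t_n|\to\infty$ such that $w(\cdot+t_n)\to\tilde w\in\mc S\setminus\{0\}$. Then $\mc H(\tilde w)=\mc H(w)$. In Proposition \ref{prop_stability}, with $v_n=w(\cdot+t_n)$ and $w_n=\tilde w$, the right-hand sides vanish. So $w(\cdot+t_n-\tau_n)=\tilde w$ for all large $n$, with $\tau_n\to0$, and $w$ is periodic. The last claim follows from the continuity of $\mc H$.
\end{proof}

Let $\T:=\R/2\pi\mathbb Z$. For $\kappa>0$ let $P_\kappa$ be the Fourier multiplier on $\T$ with symbol $\Theta(i\kappa j)$, $j\in\mathbb Z$. If $V>0$ and $v=V(\kappa\,\cdot)$, then
\begin{equation}\label{eq_rescaled}
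Pv-v^p=(P_\kappa V-V^p)(\kappa\,\cdot).
\end{equation}
Since $P_\kappa$ is elliptic, a bootstrap in $H^r(\T)$ shows that periodic elements of $\mc S$ are smooth.

\begin{proposition}\label{prop_continuation}
Let $w=W(\kappa_0\,\cdot)\in\mc S_{h_0}$ be nonconstant, with minimal period $2\pi/\kappa_0$. For $h$ near $h_0$ there is a $C^1$ curve $h\mapsto(V_h,\kappa_h)\in C^2(\T)\times(0,\infty)$, equal to $(W,\kappa_0)$ at $h_0$, such that $V_h(\kappa_h\,\cdot)$ belongs to $\mc S_h$ and has minimal period $2\pi/\kappa_h$.
\end{proposition}

\begin{proof}
The map $(V,\kappa)\mapsto V(\kappa\,\cdot)$ is of class $C^1$ from $H^{7}(\T)\times(0,\infty)$ to $X^5\subset X$. Hence
\[
F(V,\kappa,\beta):=\Big(P_\kappa V-V^p+\beta W',\ \int_\T(V-W)W',\ \mc H(V(\kappa\,\cdot))\Big)
\]
is of class $C^1$ near $(W,\kappa_0,0)$, from $H^{7+2s}(\T)\times\R^2$ to $H^7(\T)\times\R^2$. Its differential at that point is a compact perturbation of an isomorphism. Let $(\dot V,\dot\kappa,\dot\beta)$ belong to its kernel. For all $V>0$ and $\kappa$ we have
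\begin{equation}\label{eq_orthogonal}
\int_\T(P_\kappa V-V^p)V'=0 .
\end{equation}
Differentiating this identity at $(W,\kappa_0)$ we find $\dot\beta=0$. Differentiating \eqref{eq_rescaled}, we then see that
\[
\psi(t):=\dot V(\kappa_0t)+\dot\kappa\,t\,W'(\kappa_0t)
\]
belongs to $E_{pw^{p-1}}$. The third component of $F$ gives $\omega(\psi,w')=0$, so $\psi$ is a multiple of $w'$ by Theorem \ref{theorem_two}. In particular $\psi$ is bounded, whence $\dot\kappa=0$. The second component now gives $\dot V=0$.

By the inverse function theorem we can solve $F=(0,0,h)$ for $h$ near $h_0$. By \eqref{eq_orthogonal}, $\beta\int_\T W'V_h'=0$, so $\beta=0$ and $V_h(\kappa_h\,\cdot)\in\mc S_h$. If $V_{h}$ had period $2\pi/j_h$ with $j_h\ge2$ along a sequence $h\to h_0$, then $W$ would be constant or have a period smaller than $2\pi$.
\end{proof}

Nonconstant periodic solutions do exist. Consider $P_\kappa V=V^p$ among the even functions of $H^{7+2s}(\T)$. At $(c_*,\xi_*)$ the kernel of the linearization is spanned by the cosine, and the eigenvalue $\Theta(i\kappa)-p\Theta(0)$ has a positive derivative in $\kappa$. The theorem on bifurcation from a simple eigenvalue \cite{CR} gives a continuous branch of solutions
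\begin{equation}\label{eq_branch}
V=c_*+\e\cos+o(\e)\ \text{ in }C^2(\T),\qquad\kappa=\xi_*+o(1),\qquad\text{as }\e\to0 .
\end{equation}

\begin{proposition}\label{prop_count}
The set $\mc S_h$ is empty for $h\notin[h_*,0]$ and is a single periodic orbit for $h\in(h_*,0)$. Furthermore $\mc S_{h_*}=\{c_*\}$, and all elements of $\mc S_0$ tend to $0$ as $|t|\to\infty$.
\end{proposition}

\begin{proof}
Let $h\notin\{h_*,0\}$. By Proposition \ref{prop_periodic}, $\mc S_h$ consists of nonconstant periodic orbits. By Proposition \ref{prop_stability}(i) each of them is open in the compact set $\mc S_h$. So their number $\mc N(h)$ is finite.

We claim that $\mc N$ is locally constant on $\R\setminus\{h_*,0\}$. Let $h_n\to h$. By Proposition \ref{prop_continuation}, $\mc N(h_n)\ge\mc N(h)$ for large $n$. Suppose that the inequality is strict along a subsequence, and choose $\mc N(h)+1$ elements of $\mc S_{h_n}$ on distinct orbits. Up to a subsequence they converge to elements of $\mc S_h$, two of which lie on the same orbit. After a translation these two limits coincide. By Proposition \ref{prop_stability}(i) the two corresponding orbits in $\mc S_{h_n}$ coincide for large $n$, a contradiction.

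Since $\mc H$ is bounded on $\mc S$, it follows that $\mc N=0$ on $(-\infty,h_*)\cup(0,\infty)$. By Proposition \ref{prop_continuation}, neither $\mc S_{h_*}$ nor $\mc S_0$ can then contain a nonconstant periodic function. Together with Proposition \ref{prop_periodic}, this proves the claims on these two sets. On $(h_*,0)$ the function $\mc N$ is constant, and it is positive by \eqref{eq_branch}.

Suppose that $\mc N\ge2$ on $(h_*,0)$. Take $\e_n\to0^+$ and $v_n,w_n\in\mc S_{h_*+\e_n^2}$ on distinct orbits. Both sequences converge to $c_*$. By Proposition \ref{prop_stability}(ii), $(v_n-c_*)/\e_n$ is bounded in $X$. Any weak limit $\psi$ belongs to the space \eqref{eq_E_constant}, and it is nonzero because \eqref{ineq_expansion} gives $\omega(\psi,\psi')=-2$. The same holds for $w_n$. Since the convergence is locally uniform, after passing to a subsequence and translating by bounded amounts we may assume that $v_n(0)=w_n(0)=c_*$ and
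\[
\frac{v_n-c_*}{\e_n}\rightharpoonup A_1\sin\xi_*t,\qquad\frac{w_n-c_*}{\e_n}\rightharpoonup A_2\sin\xi_*t,\qquad A_1,A_2>0 .
\]
Let $d_n:=\norm{v_n-w_n}_X$, so that $0<d_n\le C\e_n$. By Proposition \ref{prop_limits}, a subsequence of $(v_n-w_n)/d_n$ converges weakly to a nonzero element of \eqref{eq_E_constant} vanishing at $0$, that is to $A_3\sin\xi_*t$ with $A_3\neq0$. Dividing \eqref{ineq_expansion} by $d_n\e_n$ and passing to the limit, we get $\omega(\sin\xi_*t,\cos\xi_*t)=0$. This contradicts Theorem \ref{theorem_two}.
\end{proof}

\begin{proposition}\label{prop_homoclinic}
The set $\mc S_0\setminus\{0\}$ contains at most one orbit. If $w$ belongs to it, then $e^{-mt}w(t)$ has a finite positive limit as $t\to-\infty$.
\end{proposition}

\begin{proof}
Let $w\in\mc S_0\setminus\{0\}$, $|a|<m$ and $0<\e<\Theta(a)$, and note that $\Theta(a)\le\Theta(0)$. Since $w$ vanishes at infinity, $w^p\le\e w+Ce^{at}$, so $w\le\e\,k*w+Ce^{at}$. Iterating this inequality, and using that $w$ is bounded, we get $w\le Ce^{at}$. Therefore $w\le C_ae^{-a|t|}$ for every $a<m$, and
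\[
I(w):=\int_\R w^pe^{-mt}\,dt\in(0,\infty).
\]
Let $k_1:=k-c_0e^{mt}$. By \eqref{eq_series}, $e^{-at}k_1\in L^1(\R)$ for $a\in(m,m+2)$. We have
\[
w=c_0I(w)e^{mt}+k_1*w^p,
\]
and the last term is $O(e^{at})$ for some $a>m$. This proves the second claim.

Let $v$ be another element of $\mc S_0\setminus\{0\}$. After a translation $I(v)=I(w)$. Then $\phi:=v-w$ satisfies $|\phi|\le Ce^{at}$ on $\R$ for some $a\in(m,m+2)$, and $\phi=k_1*(q\phi)$ with $q$ as in \eqref{eq_difference}. Since $q\le Ce^{-\eta|t|}$ for some $\eta>0$, we can raise $a$ by any amount up to $\eta$, as long as it stays below $m+2$. After finitely many steps $a>\sigma$. As $\phi$ is bounded, $\phi\in H^0_\sigma$. From $P\phi=q\phi$ and Proposition \ref{prop_P}(i) we get $\phi\in H^{1+2s}_\sigma$, so $\phi=0$ by \eqref{ineq_weighted}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{theorem_classification}}]
Let $h\in(h_*,0)$. The set $\mc S_h$ is a single orbit and is invariant under reflection, so it contains an even function. By Proposition \ref{prop_continuation} its minimal period $T(h)$ is of class $C^1$. Along the branch \eqref{eq_branch} the invariant $\mc H$ is continuous, larger than $h_*$ for $\e\ne0$, and tends to $h_*$. Hence $T(h)\to2\pi/\xi_*$ as $h\to h_*$.

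Let $\mc I$ be the set of $h\in(h_*,0)$ for which the elements of $\mc S_h$ have exactly two critical points per minimal period, both nondegenerate. It is nonempty by \eqref{eq_branch} and open by Proposition \ref{prop_continuation}. If $h\in(h_*,0)$ is a limit point of $\mc I$, then $\mc S_h$ contains an even function $w$ which is nonincreasing on $[0,T(h)/2]$. The function $f:=-(w^p)'$ is odd, periodic, nonzero, and nonnegative on this interval. By \eqref{eq_series},
\begin{equation}\label{eq_shape}
-w'=\sum_{j=0}^\infty c_jy_j,\qquad y_j:=e^{-m_j|\cdot|}*f .
\end{equation}
Each $y_j$ solves $-y_j''+m_j^2y_j=2m_jf$ and vanishes at $0$ and $T(h)/2$. So it is positive between these points and has nonzero derivative at both. Since $-w'\ge c_0y_0$ there, $h\in\mc I$. We conclude that $\mc I=(h_*,0)$, and we let $\Psi_h$ be the even element of $\mc S_h$ which has its maximum at $0$.

By Corollary \ref{cor_S}, $\Psi_h(0)\ge c_*$. Every limit point of $\Psi_h$ as $h\to0$ is thus an even element of $\mc S_0\setminus\{0\}$. It is not periodic, so $T(h)\to\infty$. We call one such limit point $\Psi_0$, and we set $\Psi_{h_*}:=c_*$. Then (iii) follows from Proposition \ref{prop_homoclinic}.

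Finally, (iv) follows from Propositions \ref{prop_radial}, \ref{prop_count} and \ref{prop_homoclinic}. For $\alpha=0$ the bubbles centred at $0$ correspond to decaying elements of $\mc S$, that is to $h=0$.
\end{proof}

\section{The Blow-Up Analysis}\label{sec_blowup}

In this section $\alpha=0$, and $\bar u(r)$ denotes the mean of $u$ on $\partial B_r$. We use the following result, which is stated in \cite{CJSX} for the Caffarelli--Silvestre extension of $u$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CJSX}}]\label{theorem_CJSX}
Let $u$ be as in Theorem \ref{theorem_asymptotics}, and suppose that it does not extend continuously to $0$. Then $C^{-1}|x|^{-\mu}\le u(x)\le C|x|^{-\mu}$ near $0$ for some $C>0$, and $u(x)=\bar u(|x|)(1+O(|x|))$ as $x\to0$.
\end{theorem}

\begin{proposition}\label{prop_approximate}
Let $u$ be as in Theorem \ref{theorem_CJSX}. If $R$ is large enough, there exists $v\in\mc A$ such that $v(t)=e^{\mu t}\bar u(e^t)$ near $-\infty$ and the translates $v_\tau:=v(\cdot+\tau)$ satisfy
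\begin{equation}\label{ineq_error}
\norm{\mc E(v_\tau)}_{X^1}\le Ce^{\tau}.
\end{equation}
They are precompact in $X$, and their limit points as $\tau\to-\infty$ are elements of $\mc S$ with positive infimum.
\end{proposition}

\begin{proof}
For small $\la$ the solutions $\la^\mu u(\la x)$ are bounded in $\mc L_s$, and they lie between two positive constants on $B_3\setminus B_{1/3}$. By interior regularity all their derivatives are bounded on $B_2\setminus B_{1/2}$. Hence there is a function $v$ on $\R$, equal to $e^{\mu t}\bar u(e^t)$ near $-\infty$, which lies between two positive constants and has bounded derivatives of every order. We first consider any such $v$.

Since $P$ commutes with translations and maps $X^{r+2s}$ to $X^r$, the functions $Pv$ and $\mc E(v)=Pv-v^p$ are bounded together with all their derivatives. By Propositions \ref{prop_kernel} and \ref{prop_P}(iv), the function $U(x):=|x|^{-\mu}v(\log|x|)$ satisfies $(-\Delta)^sU=|x|^{-\mu-2s}(Pv)(\log|x|)$. The difference $U-\bar u\in\mc L_s$ vanishes near $0$, so its fractional Laplacian is bounded near $0$. Moreover, by Theorem \ref{theorem_CJSX} and Taylor's formula, in which the linear term has mean zero,
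\[
(-\Delta)^s\bar u=\overline{u^p}=\bar u^p\,(1+O(|x|^2)).
\]
Therefore $\mc E(v)=O(e^{2t}+e^{(\mu+2s)t})$ as $t\to-\infty$, where $\mu+2s=N/2+s>1$. Interpolating on unit intervals with the bounds on higher derivatives, we get $|\mc E(v)|+|\mc E(v)'|\le C\min\{1,e^{\beta t}\}$ for some $\beta>1$. Since $e^{-2\sigma|t|}\le e^{-2t}$,
\[
\norm{\mc E(v_\tau)}_{X^1}^2\le Ce^{2\tau}\int_\R e^{-2t}\big(|\mc E(v)|^2+|\mc E(v)'|^2\big)dt\le Ce^{2\tau}.
\]

The translates $v_\tau$ are precompact in $C^\infty_{loc}$ and in $X$. Their limit points as $\tau\to-\infty$ lie between two positive constants and solve $Pw=w^p$, so they belong to $\mc S$. Take $R\ge\sup v$. By Corollary \ref{cor_S} there is $t_1$ such that $|v'|\le(\mu+\delta)v$ on $(-\infty,t_1]$. Let $\zeta:\R\to(-\infty,t_1]$ be smooth, equal to $t$ near $-\infty$ and constant near $+\infty$, with $0\le\zeta'\le1$. Then $v\circ\zeta\in\mc A$, and everything proved so far applies to it. We replace $v$ by $v\circ\zeta$.
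\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{theorem_asymptotics}}]
Suppose that $u$ does not extend continuously to $0$, and let $v$ be given by Proposition \ref{prop_approximate}. By \eqref{eq_pohozaev} and \eqref{ineq_error}, $\mc H(v_\tau)$ has a limit $h$ as $\tau\to-\infty$, and
\begin{equation}\label{ineq_H_rate}
|\mc H(v_\tau)-h|\le C\int_{-\infty}^\tau\norm{v_t'}_{L^2(-1,1)}e^{t}\,dt\le Ce^\tau .
\end{equation}
All limit points of $v_\tau$ belong to $\mc S_h$ and have positive infimum, so $h\in[h_*,0)$. In view of Theorem \ref{theorem_CJSX}, it suffices to find $w\in\mc S_h$ with $v-w=O(e^t)$ as $t\to-\infty$.

Assume first that $h>h_*$. Every sequence $\tau_n\to-\infty$ has a subsequence to which Proposition \ref{prop_stability}(i) applies, with $v_n=v_{\tau_n}$ and $w_n$ equal to the limit. Hence $\operatorname{dist}_X(v_\tau,\mc S_h)=O(e^\tau)$. So for all large integers $j$ there is $w_j\in\mc S_h$ such that
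\[
|v-w_j|\le Ce^{-j}\quad\text{on }[-j,-j+1+T(h)].
\]
Thus $|w_{j+1}-w_j|\le Ce^{-j}$ on an interval of length $T(h)$, and by periodicity on $\R$. It follows that $w_j$ converges uniformly to some $w\in\mc S_h$, with $|w_j-w|\le Ce^{-j}$. Then $v-w=O(e^t)$.

If $h=h_*$, let $D(\tau):=\sup_{t\le\tau}\norm{v_t-c_*}_X$. By Proposition \ref{prop_stability}(ii), \eqref{ineq_error} and the first inequality in \eqref{ineq_H_rate},
\[
D(\tau)^2\le C\big(e^{2\tau}+D(\tau)e^\tau\big)\quad\text{for }\tau\text{ near }-\infty .
\]
Hence $D(\tau)=O(e^\tau)$, and we can take $w=c_*$.
\end{proof}

\section{The case \texorpdfstring{$1<s<2$}{1<s<2}}\label{sec_higher}

\begin{proof}[\textbf{Proof of Theorem \ref{theorem_higher}}]
For $\alpha=0$, the proof of Theorem \ref{theorem_classification} uses $s<1$ only in Lemma \ref{lemma_symbol} and through the positivity of the coefficients $c_j$ with $j\ge1$. Elsewhere it needs only $m>0$ and $s<2$, that is $0<m<\sigma<m+2$.

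In Lemma \ref{lemma_symbol}, \eqref{eq_argument} and \eqref{ineq_argument} still hold, but the first integral in \eqref{eq_argument} is now negative. It is larger than $-\int_0^1\gamma\,dx=-\pi/2$. So $|\vartheta|<\pi/2$ for $\xi>0$, while $\vartheta=0$ for $\xi=0$, and the left-hand side of \eqref{ineq_symbol} is continuous and positive on $\R$. As $\xi\to\infty$ we have $\gamma\to\pi/2$ locally uniformly, hence $\vartheta\to\pi/2$. Thus $\vartheta>0$ and \eqref{ineq_symbol} holds for large $\xi$, and the lemma follows.

The positivity of the $c_j$ served for the monotonicity of $\Theta(i\xi)$ and in \eqref{eq_shape}. Now $\Theta(\la)=(m^2-\la^2)\tilde\Theta(\la)$, where $\tilde\Theta$ is given by \eqref{def_Theta} with $(\sigma+1,s-1)$ in place of $(\sigma,s)$. Since $s-1\in(0,1)$, the kernel $\tilde k$ of $1/\tilde\Theta$ has an expansion \eqref{eq_series} with positive coefficients. So $\Theta(i\xi)$ again has a positive derivative for $\xi>0$. Moreover $-w'=(2m)^{-1}e^{-m|\cdot|}*(\tilde k*f)$, and we apply the argument following \eqref{eq_shape} to each of the two convolutions in turn.
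\end{proof}

\appendix
\section{A proof of Proposition \ref{prop_reflection}}\label{sec_appendix}

We represent $G_\alpha$ through the extension to $\R^{N+1}_+$, see \cite{CS,Si}. We regard $\R^{N+1}_+$ as the hyperbolic space. Its points are $z=(x,y)$, its volume is $y^{-N-1}dz$, and its distance $d$ is given by $\cosh d(z,z')=1+|z-z'|^2/(2yy')$. We identify $x'\in\R^N$ with $(x',0)$ and set
\[
\Pi(z,x'):=\Big(\frac{y}{|z-x'|^2}\Big)^{\mu},\qquad \mc V(z):=\frac{\alpha y^2}{|x|^2}.
\]
We also write $\Pi$ for the integral operator with this kernel, from $\R^N$ to the hyperbolic space, and $\Pi^{\rm t}$ for its transpose.

\begin{lemma}\label{lemma_series}
Let $\alpha>0$. There are $C>0$ and an integral operator $\Phi$ on the hyperbolic space, whose kernel is a positive strictly decreasing function of $d$, such that
\begin{equation}\label{eq_dyson}
G_\alpha=G_0+C\sum_{j=1}^\infty\Pi^{\rm t}\,\mc V\,(\Phi\mc V)^{j-1}\,\Pi .
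\end{equation}
\end{lemma}

\begin{proof}
Let $V:=\alpha|x|^{-2}$. Truncating $V$ and using monotone convergence we obtain the Dyson series
\[
e^{-tL_\alpha}=\sum_{j=0}^\infty\int_{t_0+\dots+t_j=t}e^{t_0\Delta}Ve^{t_1\Delta}\cdots Ve^{t_j\Delta}.
\]
The Neumann heat kernel of $y^{2s-1}\partial_y(y^{1-2s}\partial_y)$ with respect to $y^{1-2s}dy$ is
\[
b_t(y,y')=\frac{(yy')^s}{2t}e^{-\frac{y^2+y'^2}{4t}}I_{-s}\Big(\frac{yy'}{2t}\Big),\qquad b_t(0,y)=Ct^{s-1}e^{-y^2/4t}.
\]
By the semigroup property, $(t_0+\dots+t_j)^{s-1}$ is a fixed multiple of
\[
\int_{(0,\infty)^j}b_{t_0}(0,y_1)\,b_{t_1}(y_1,y_2)\cdots b_{t_j}(y_j,0)\prod_{i=1}^jy_i^{1-2s}dy_i .
\]
We insert both formulas in the definition of $G_\alpha$ and integrate in each $t_i$. The $j$-th term becomes a chain of $j+1$ kernels $\mc G(z,z'):=\int_0^\infty e^{t\Delta}(x,x')b_t(y,y')\,dt$ separated by factors $V$, with endpoints on $\{y=0\}$. We have $\mc G(z,x')=Cy^{-\mu}\Pi(z,x')$ and, substituting $\tau=yy'/2t$,
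\[
\mc G(z,z')=(yy')^{-\mu}\Phi(z,z'),\qquad\Phi(z,z'):=C\int_0^\infty\tau^{\frac N2-1}e^{-\tau\cosh d(z,z')}I_{-s}(\tau)\,d\tau .
\]
Here $I_{-s}>0$ because $s<1$. Since $y^{-2\mu}Vy^{1-2s}=\mc V\,y^{-N-1}$, \eqref{eq_dyson} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop_reflection}}]
Extend $J$ and the inversion to $\R^{N+1}_+$ by the same formulas, and let $B^+$ be the half-ball with base $B$. We have $y^*=J(z)^2y$ and $|z^*-z'^*|=J(z)J(z')|z-z'|$, so the inversion is a hyperbolic isometry. Moreover
\begin{equation}\label{eq_inversion}
J(z)^{-2}|z^*-z'|^2-|z-z'|^2=\rho^{-2}\big(\rho^2-|z-x_0|^2\big)\big(\rho^2-|z'-x_0|^2\big).
\end{equation}

Let $\widetilde F$ denote $F^\sharp$ if $F$ is an argument of $G_0$ or $\Pi$, $F^*$ if it is a value of $G_0$ or $\Pi^{\rm t}$, and $z\mapsto F(z^*)$ if it is a function on $\R^{N+1}_+$. Call $F$ \emph{ordered} if $0\le F\le\widetilde F$ in $B$, respectively in $B^+$. Let $K$ be any of $G_0,\Pi,\Phi,\Pi^{\rm t}$. Changing variables by the inversion in the exterior region, at each point of $B$ or $B^+$ we have
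\[
KF=\int(aF+b\widetilde F),\qquad\widetilde{KF}=\int(bF+a\widetilde F),
\]
with integrals over $B$ or $B^+$. Here $a$ is the kernel of $K$, and $b$ is its transform in the first variable. By \eqref{eq_inversion}, $a>b>0$. Hence $K$ maps ordered functions to ordered functions. If in addition $F\neq\widetilde F$ on a set of positive measure, then $KF<\widetilde{KF}$ wherever $KF$ is finite. This proves the proposition for $\alpha=0$.

Let $\alpha>0$. Then $\mc V=\alpha/\sinh^2d(z,\ell)$, where $\ell$ is the geodesic $\{x=0\}$. Since $0\notin\overline B$, this geodesic does not meet $\overline{B^+}$. By \eqref{eq_inversion}, $d(z^*,z')<d(z,z')$ for $z\in B^+$ and $z'\in\ell$, so $\mc V<\widetilde{\mc V}$ in $B^+$. It follows that every term of \eqref{eq_dyson}, applied to $f$, is ordered. If $f\not\equiv0$, the term $\Pi^{\rm t}\mc V\Pi f$ gives the strict inequality.
\end{proof}

\end{document}
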